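\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Remark}[Proposition]{Remark}
\newtheorem{Conjecture}[Proposition]{Conjecture}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}

\title{Tangency valuations and Arnold's conjecture on hyperbolic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arnold conjectured that a domain in real projective space whose boundary has non-degenerate second fundamental form, with $k$ concave directions, contains a projective subspace of dimension $k$. Khovanskii and Novikov proved this for convex-concave sets in $\RP^3$, and conjectured it for convex-concave sets in all dimensions. We show that both conjectures fail in $\RP^n$ for every $n\geq 4$ and every indefinite signature, already for smooth convex-concave domains that can be deformed to a solid quadric without degeneration. This settles the conjecture of Khovanskii and Novikov in all cases. The obstruction is a valuation concentrated at the points of tangency to a twisting field of planes. We also construct domains of large signature that contain no line, or no plane. Arnold's conjecture for general domains in $\RP^3$ is left open.
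\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

A closed connected hypersurface in $\RP^n$, $n\geq 3$, with definite second fundamental form bounds a convex body in some affine chart. In particular there is a point on one side of it, and a hyperplane on the other. A non-degenerate quadric of any signature has a similar property: the hypersurface $|x|=|\eta|$, where $\eta\in\R^{k+1}$ and $x\in \R^{l+1}$, separates the $k$-dimensional subspace $\{x=0\}$ from the $l$-dimensional subspace $\{\eta=0\}$. Arnold \cite{arnold} conjectured that the signature of the second fundamental form alone is responsible for this.

Khovanskii and Novikov studied the problem in \cite{KN_line, KN_duality, KN_affine}. They singled out the convex-concave sets. These are sets sliced into convex bodies by the subspaces through a fixed axis, with the slices depending concavely on the subspace. In \cite{KN_line} they proved that a convex-concave subset of $\RP^3$ contains a line. In \cite{KN_duality} they stated the corresponding conjecture in all dimensions, and showed that it is compatible with a duality. Affine variants, with prescribed behaviour at infinity, are the subject of \cite{KN_affine}. To our knowledge, the theorem in $\RP^3$ is the only indefinite case of the convex-concave conjecture that had been decided.

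Our approach has a parallel in contact integral geometry. Faifman \cite{faifman} attached to a contact manifold a family of valuations which are concentrated on the contact hyperplanes. Such a valuation sees a hypersurface only at its points of tangency to the contact structure. The contribution of each point is read from one matrix, the difference between the second fundamental forms of the hypersurface and of the distribution. The twisting of the distribution enters this matrix as its skew part, and cannot make it singular when the symmetric part is definite. For instance, all contact points of a strongly convex hypersurface in the standard contact space are non-degenerate \cite[sections 6.1 and 8.3]{faifman}.

Two similar features appear in our treatment of Arnold's problem. A valuation concentrated on a field of planes will certify the absence of subspaces, and the twisting will supply the required curvature. We need no results from the theory of valuations on manifolds.

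\subsection{Informal summary}

A convex-concave set in $\RP^4$ is a periodic family of convex bodies $K(z)\subset\R^3$. We fix a plane $H_z\subset\R^3$ that turns with $z$, and measure $K(z)$ only at its points of tangency to translates of $H_z$. A suitable weighted average of these measurements is a monotone valuation that vanishes on lines. It remains to make it negative.

We start from a union of lines whose slices are flat ellipses lying in $H_z$, and lift each slice out of $H_z$ by an amount of order $\delta$. This lowers the valuation by $\delta$. It also destroys concavity, and one expects to restore it only by thickening the slices by an amount of order $\delta$ as well. However, if the ellipses are deformed correctly while they are lifted, then at every point of tangency the offending diagonal entry of the Hessian is, to first order, a multiple of the off-diagonal entry, which records the twisting. A thickening of order $\delta^2$ is then enough, and the valuation stays negative.

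\subsection{Main results}

Throughout, $k,l\geq 1$ and $n=k+l+1$. A $d$-plane is a projective subspace of dimension $d$. A domain is an open set $\Omega\subset\RP^n$ bounded by a smooth, closed, connected hypersurface. If $\Omega=\{G<0\}$ locally in an affine chart, with $dG\neq0$, then the second fundamental form of $\partial\Omega$ is the restriction of $\Hess G$ to $\ker dG$. Up to a positive factor, it does not depend on the choices.

\begin{Definition}
A domain has \emph{type $(k,l)$} if at every boundary point its second fundamental form has $k$ negative and $l$ positive eigenvalues. It is \emph{standard} if it can be joined to the solid quadric $\{|x|<|\eta|\}$ by an isotopy through domains of type $(k,l)$.
\end{Definition}

The exterior of a domain of type $(k,l)$ has type $(l,k)$. Arnold's conjecture, in the form given in \cite{KN_line}, therefore amounts to the following.

\begin{Conjecture}[Arnold]\label{conj:arnold}
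A domain of type $(k,l)$ contains a $k$-plane.
\end{Conjecture}

Let $\Lambda\subset\RP^n$ be an $l$-plane. A closed set $A$ disjoint from $\Lambda$ is \emph{convex-concave of type $(k,l)$} if it has two properties. First, every $(l+1)$-plane through $\Lambda$ meets $A$ in a non-empty convex set. Second, for every $(l-1)$-plane $T\subset\Lambda$, the image of $A$ under the projection from $T$ has open convex complement in $\RP^{k+1}$.

\begin{Conjecture}[Khovanskii--Novikov \cite{KN_duality}]\label{conj:KN}
A convex-concave set of type $(k,l)$ contains a $k$-plane.
\end{Conjecture}

\begin{Theorem}\label{mainthm:all_signatures}
For every $(k,l)\neq(1,1)$ there is a standard domain of type $(k,l)$ whose closure is convex-concave and contains no $k$-plane.
\end{Theorem}

Combined with \cite{KN_line}, this gives a complete answer to the second conjecture.

\begin{Corollary}
Conjecture \ref{conj:KN} holds if and only if $(k,l)=(1,1)$. Conjecture \ref{conj:arnold} fails for every $(k,l)\neq(1,1)$, even for standard domains.
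\end{Corollary}

One may ask whether a subspace of somewhat smaller dimension must be present. The next three results show that the loss can be very large.

\begin{Theorem}\label{mainthm:no_line}
If $l\geq 6k-4$, there is a standard domain of type $(k,l)$ whose closure is convex-concave and contains no line.
\end{Theorem}

\begin{Theorem}\label{mainthm:log}
For $k=l=m-1$, there is a standard domain of type $(k,l)$ whose closure is convex-concave and contains no $d$-plane with $d+1>196\,m/(\log m)^2$.
\end{Theorem}

\begin{Theorem}\label{mainthm:no_plane}
If $2\leq k\leq l$, there is a standard domain of type $(k,l)$ whose closure contains no $2$-plane.
\end{Theorem}

The domains in Theorem \ref{mainthm:no_plane} are not claimed to be convex-concave. We do not settle Conjecture \ref{conj:arnold} for $(k,l)=(1,1)$, where by \cite{KN_line} a counterexample could not be convex-concave.

\begin{Remark}
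If the topology is unrestricted, a counterexample of type $(1,2)$ to Conjecture \ref{conj:arnold} can be read off from Cartan's isoparametric cubic $P$ on $S^4$ \cite{cartan}. For $0<\theta<\pi/6$, the level set $P=\cos3\theta$ has principal curvatures $\cot(\theta+j\pi/3)$, $j=0,1,2$. The domain $\{|P|>\cos 3\theta\}\subset\RP^4$ contains no line, because $P$ is odd. Its boundary is not homeomorphic to a quadric, and it has no bearing on Conjecture \ref{conj:KN}. This example is the reason we insist on standard domains.
\end{Remark}

\begin{Remark}
The slices of a convex-concave set form an odd fan in the sense of Ioffe \cite{ioffe}, and the $k$-planes in the set are the linear selections of the fan. We claim no priority for the bare existence of fans without linear selections in unspecified dimension. The point of Theorem \ref{mainthm:all_signatures} is the exact range. The proof of Theorem \ref{mainthm:log} uses a variant of the logarithmic twisting of Kalton and Peck \cite{kalton_peck}.
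\end{Remark}

\subsection{Plan of the paper}

In section \ref{sec:basics} we describe convex-concave sets by their support functions, and show that they can be smoothed to standard domains. In section \ref{sec:four} we introduce the tangency valuations and construct the basic example in $\RP^4$. Theorems \ref{mainthm:all_signatures}, \ref{mainthm:no_line} and \ref{mainthm:log} are proved in section \ref{sec:higher}. In section \ref{sec:ribbons} we prove Theorem \ref{mainthm:no_plane} by bending a thin ribbon in a quadric. A general position lemma is deferred to the appendix.

\section{Preliminaries}\label{sec:basics}

\subsection{Notation}

Let $V$ and $W$ be Euclidean spaces of dimensions $k+1$ and $l+1$, each identified with its dual. Points of $\RP^n=\mathbb P(V\oplus W)$ are written $[\eta:x]$, and the axis is $\Lambda=\{\eta=0\}$. The letter $\xi$ denotes a covector on $W$. Subscripts that are variables denote partial derivatives. For the basic facts on support functions we refer to \cite{schneider}.

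\subsection{Two elementary lemmas}

The first is the form in which we use the principle that a skew term does not spoil definiteness.

\begin{Lemma}\label{lem:skew}
Let $q$ be a quadratic form on $E_+\oplus E_-$ which is positive definite on $E_+$ and negative definite on $E_-$. Then $q$ has $\dim E_+$ positive and $\dim E_-$ negative eigenvalues, whatever the mixed terms are.
\end{Lemma}
\proof
Change the sign of the rows of the matrix of $q$ that correspond to $E_-$. The result is a positive definite matrix plus a skew one, so it is invertible. This remains true as the mixed terms are scaled to zero, so they do not affect the signature.
\endproof

Write $\eta(z)=(\cos z,\sin z)$.

\begin{Lemma}\label{lem:barrier}
Let $f$ be a continuous $2\pi$-periodic function. Assume that for every $z$ there is a $C^2$ function $\psi$, defined near $0$, with
\[\psi(0)=f(z),\qquad \psi(\tau)\leq f(z+\tau),\qquad \psi''(0)+\psi(0)\geq0.\]
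Then the function $r\eta(z)\mapsto rf(z)$, $r\geq0$, is convex on $\R^2$.
\end{Lemma}
\proof
The Hessian of $r\eta(z+\tau)\mapsto r\psi(\tau)$ is $r(\psi''+\psi)d\tau^2$. Thus along a segment that misses the origin, our function is touched from below at every point by a $C^2$ function with non-negative second derivative at that point. After we add a small strongly convex function and subtract any affine function, it can have no interior maximum on the segment. Hence it is convex there. Segments through the origin follow by continuity.
\endproof

\subsection{Convex-concave sets}

Let $\mathcal H(W,V)$ be the set of functions $h:W\times V\to\R$ that are convex and positively $1$-homogeneous in each variable separately, and satisfy $h(-\xi,-\eta)=h(\xi,\eta)$. Such functions are continuous. For $h\in\mathcal H(W,V)$ set
\[A_h=\{[\eta:x]\ :\ \eta\neq0,\ \ \langle\xi,x\rangle\leq h(\xi,\eta)\text{ for all }\xi\in W\}.\]
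This is a compact set, and its slice over $\eta$ is the compact convex set with support function $h(\cdot,\eta)$.

Every $(l-1)$-plane in $\Lambda$ is given by an equation $\langle\xi,x\rangle=0$, and the projection from it is $[\eta:x]\mapsto[\eta:\tau]$ with $\tau=\langle\xi,x\rangle$. The image of $A_h$ is $\{-h(\xi,-\eta)\leq\tau\leq h(\xi,\eta)\}$. Its complement is the projectivization of the open convex cone $\{\tau>h(\xi,\eta)\}$. Thus $A_h$ is convex-concave.

As $A_h$ misses $\Lambda$, a $d$-plane in $A_h$ is the graph of a linear map $L:E\to W$, defined on a subspace $E\subset V$ of dimension $d+1$, such that
\begin{equation}\label{eq:minorant}
\langle\xi,L\eta\rangle\leq h(\xi,\eta)\qquad\text{for all }\xi\in W,\ \eta\in E.
\end{equation}

\begin{Definition}
A function $h\in\mathcal H(W,V)$ is \emph{regular} if it is smooth for $\xi,\eta\neq0$, and the Hessians $h_{\xi\xi}$ and $h_{\eta\eta}$ are positive definite on $\xi^\perp$ and $\eta^\perp$, respectively.
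\end{Definition}

\begin{Proposition}\label{prop:regular}
If $h$ is regular, then $A_h$ is the closure of a standard domain of type $(k,l)$.
\end{Proposition}
\proof
The slices are smooth convex bodies of positive curvature. Hence $(\xi,\eta)\mapsto[\eta:h_\xi]$ is an embedding of $(S^l\times S^k)/\pm1$ with image $\partial A_h$. Euler's identities show that $\nu=(-h_\eta,\xi)$ annihilates the tangent space to the cone over $\partial A_h$ at the point $(\eta,h_\xi)$, and it points outwards. Up to a positive factor, the second fundamental form is therefore
\[\langle d\nu,d(\eta,h_\xi)\rangle=\langle d\xi,dh_\xi\rangle-\langle d\eta,dh_\eta\rangle=h_{\xi\xi}(d\xi,d\xi)-h_{\eta\eta}(d\eta,d\eta),\]
the mixed derivatives having cancelled. So the type is $(k,l)$. The regular functions form a convex set. It contains $|\xi||\eta|$, which defines the solid quadric, and this provides the isotopy.
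\endproof

\begin{Proposition}\label{prop:smoothing}
Let $h\in\mathcal H(W,V)$, and assume that $A_h$ contains no $d$-plane. Then there is a standard domain of type $(k,l)$ whose closure is convex-concave and contains no $d$-plane.
\end{Proposition}
\proof
The compact sets $A_{h+\epsilon|\xi||\eta|}$ decrease to $A_h$ as $\epsilon\to0$. By the compactness of the Grassmannian, one of them contains no $d$-plane. Fix such $\epsilon$. Average $h$ against a smooth non-negative approximate identity on $\SO(W)\times\SO(V)$. The result $h'$ lies in $\mathcal H(W,V)$, is smooth for $\xi,\eta\neq0$, and may be assumed to satisfy $|h'-h|\leq\frac\epsilon2|\xi||\eta|$. Then $h'+\frac\epsilon2|\xi||\eta|$ is regular and is at most $h+\epsilon|\xi||\eta|$. Now apply Proposition \ref{prop:regular}.
\endproof

\section{A convex-concave set in $\RP^4$ without lines}\label{sec:four}

\subsection{Tangency valuations}

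\begin{Definition}
A compactly supported positive measure $\mu$ on $W\times V$ is \emph{balanced} if $\int\xi\otimes\eta\,d\mu=0$. The corresponding \emph{tangency valuation} is
\[\phi_\mu(h)=\int h(\xi,\eta)\,d\mu(\xi,\eta).\]
\end{Definition}

Support functions are valuations on convex bodies, so $\phi_\mu$ is a valuation in the set $A_h$. It is monotone, and it depends only on those supporting hyperplanes of the slices that are selected by the support of $\mu$.

\begin{Lemma}\label{lem:obstruction}
Let $E\subset V$ be a subspace, and let $\mu$ be a balanced measure supported on $W\times E$. If $\phi_\mu(h)<0$, then $A_h$ does not contain the graph of any linear map $E\to W$.
\end{Lemma}
\proof
Integrate \eqref{eq:minorant} with respect to $\mu$. The left hand side gives zero.
\endproof

For the rest of this section $V=\R^2$, and $W$ is the space of trigonometric polynomials
\[a(t)=a_0+a_1\cos2t+a_2\sin2t,\qquad |a|^2=a_0^2+a_1^2+a_2^2.\]
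Let $e(z)\in W$ represent evaluation at $t=z$, so that $\langle e(z),a\rangle=a(z)$ and $|e(z)|=\sqrt2$. Our twisting field of planes is $H_z=e(z)^\perp$. Define
\begin{equation}\label{eq:phi}
\phi(h)=\frac1{2\pi}\int_0^{2\pi}\Big((1-\cos5z)\,h\big(e(z),\eta(z)\big)+(1+\cos5z)\,h\big(-e(z),\eta(z)\big)\Big)dz.
\end{equation}
The entries of $e(z)\otimes\eta(z)$ are trigonometric polynomials in $z$ of degree at most $3$, so they are orthogonal to $\cos5z$. Hence $\phi$ is a tangency valuation.

\subsection{Constructing the set}

Let $\delta=10^{-3}$. For $s,z\in\R/2\pi\mathbb Z$ define elements of $W$ by
\begin{align*}
X^0(s,z)(t)&=\sin(z-t)\cos(t-s)=\tfrac12\sin(z-s)+\tfrac12\sin(z+s-2t),\\
D(s,z)(t)&=\cos(z+2s+2t)+\cos(3z+2t)-\cos(3z+2s),
\end{align*}
and set $X=X^0+\delta D$. For fixed $s$, the points $[\eta(z):X^0(s,z)]$ form a line. For fixed $z$, the points $X^0(s,z)$ form an ellipse in $H_z$. The perturbed curve lies in a translate of $H_z$, since putting $t=z$ gives
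\begin{equation}\label{eq:flat}
\langle e(z),X(s,z)\rangle=\delta\cos5z\qquad\text{for all }s.
\end{equation}
Note also that
\begin{equation}\label{eq:odd}
X(s,z+\pi)=-X(s,z).
\end{equation}

The next identity is the heart of the construction. It says that to first order in $\delta$, the failure of the curves $s=\mathrm{const}$ to be lines is a combination of the tangent vector $X_s$ and the twisting term $X_{sz}$.

\begin{Lemma}\label{lem:twist}
Set $\kappa=-8\delta\sin(4z+s)$ and $\lambda=16\delta\cos(4z+s)$. Then
\[\big|X_{zz}+X+2\kappa X_{sz}+\kappa^2X_{ss}+\lambda X_s\big|\leq 224\,\delta^2.\]
\end{Lemma}
\proof
We have $X^0_{zz}+X^0=0$, and
\[X^0_s=\sin(z-t)\sin(t-s),\qquad X^0_{sz}=\cos(z-t)\sin(t-s).\]
Furthermore,
\[D_{zz}+D=-8\big(\cos(3z+2t)-\cos(3z+2s)\big)=16\sin(3z+t+s)\sin(t-s).\]
Writing $3z+t+s=(4z+s)-(z-t)$, we find
\[D_{zz}+D=16\sin(4z+s)X^0_{sz}-16\cos(4z+s)X^0_s,\]
that is, $X_{zz}+X=-2\kappa X^0_{sz}-\lambda X^0_s$. The vector to be estimated is thus
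\[\delta(2\kappa D_{sz}+\lambda D_s)+\kappa^2X_{ss}.\]
From the definitions, $|D_s|\leq\sqrt8<3$, $|D_{sz}|\leq\sqrt{40}<7$, and $|X_{ss}|\leq\frac1{\sqrt2}+\sqrt{32}\,\delta<1$. As $|\kappa|\leq8\delta$ and $|\lambda|\leq16\delta$, the norm is at most $(112+48+64)\delta^2$.
\endproof

Let $\rho=250\,\delta^2$, and let $B\subset W$ be the unit ball. Our slices are
\[K(z)=\conv\{X(s,z):s\in\R\}+\rho B.\]
Accordingly, for $r\geq0$ we define
\[h^*(\xi,r\eta(z))=r\Big(\max_s\langle\xi,X(s,z)\rangle+\rho|\xi|\Big).\]

\begin{Proposition}\label{prop:basic_example}
The function $h^*$ belongs to $\mathcal H(W,V)$, and $\phi(h^*)<0$. In particular, $A_{h^*}\subset\RP^4$ is a convex-concave set of type $(1,2)$ that contains no line.
\end{Proposition}
\proof
Homogeneity and convexity in $\xi$ are clear, and $h^*(-\xi,-\eta)=h^*(\xi,\eta)$ by \eqref{eq:odd}. To prove convexity in $\eta$, fix $\xi$ and $z$, and write $F=\langle\xi,X\rangle$. Let $s$ be a maximum point of $F(\cdot,z)$, so that $F_s(s,z)=0$. Take the values of $\kappa,\lambda$ at $(s,z)$ from Lemma \ref{lem:twist}, and let
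\[\psi(\tau)=F(s+\kappa\tau,z+\tau)+\rho|\xi|.\]
Then $\psi(\tau)\leq h^*(\xi,\eta(z+\tau))$, with equality at $\tau=0$. Since $F_s=0$,
\begin{align*}
\psi''(0)+\psi(0)&=F_{zz}+F+2\kappa F_{sz}+\kappa^2F_{ss}+\lambda F_s+\rho|\xi|\\
&\geq(\rho-224\,\delta^2)|\xi|\geq0.
\end{align*}
By Lemma \ref{lem:barrier}, $h^*(\xi,\cdot)$ is convex.

By \eqref{eq:flat}, $h^*(\pm e(z),\eta(z))=\pm\delta\cos5z+\sqrt2\rho$. Substituting in \eqref{eq:phi},
\[\phi(h^*)=-\delta+2\sqrt2\rho=-\delta\,(1-500\sqrt2\,\delta)<0.\]
The last assertion follows from Lemma \ref{lem:obstruction} with $E=V$.
\endproof

\section{Convex-concave sets in higher dimensions}\label{sec:higher}

\subsection{All signatures}

\begin{proof}[Proof of Theorem \ref{mainthm:all_signatures}]
By Proposition \ref{prop:smoothing} and Lemma \ref{lem:obstruction}, it suffices to find $h\in\mathcal H(W,V)$ and a balanced measure $\mu$ with $\phi_\mu(h)<0$. For the type $(1,2)$ this is Proposition \ref{prop:basic_example}.

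The conditions on $h$ and $\mu$ are symmetric in $V$ and $W$. Exchanging the two variables, which is the duality of \cite{KN_duality}, we obtain a pair of type $(2,1)$.

Finally, let $(h,\mu)$ be such a pair on $W_0\times V_0$, and let $W_0\subset W$, $V_0\subset V$. Compose $h$ with the orthogonal projections onto $W_0$ and $V_0$, and regard $\mu$ as a measure on $W\times V$. The value $\phi_\mu(h)$ is unchanged. Every $(k,l)\neq(1,1)$ is reached in this way from $(1,2)$ or $(2,1)$.
\end{proof}

\subsection{Removing all lines}

\begin{proof}[Proof of Theorem \ref{mainthm:no_line}]
Identify $V$ with the real polynomials of degree at most $k$. Fix distinct reals $t_1,\dots,t_{2k-1}$, and define $\pi_i:V\to\R^2$ by $\pi_i(p)=(p(t_i),p'(t_i))$. If $p,q\in V$ are linearly independent, their Wronskian is a non-zero polynomial of degree at most $2k-2$. Hence every two-dimensional subspace $E\subset V$ is mapped isomorphically onto $\R^2$ by some $\pi_i$.

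Since $\dim W\geq 6k-3$, we may write $W=(\R^3)^{2k-1}\oplus U$. Let $\xi_i$ be the component of $\xi$ in the $i$-th copy of $\R^3$, and set
\[h(\xi,\eta)=\sum_{i=1}^{2k-1}h^*(\xi_i,\pi_i\eta).\]
Then $h\in\mathcal H(W,V)$. Suppose that $L:E\to W$ satisfies \eqref{eq:minorant} with $\dim E=2$. Choose $i$ such that $\pi_i|_E$ is invertible, and take $\xi$ in the $i$-th copy of $\R^3$. We see that the graph of the $i$-th component of $L\circ(\pi_i|_E)^{-1}$ is a line in $A_{h^*}$, contradicting Proposition \ref{prop:basic_example}. Thus $A_h$ contains no line, and Proposition \ref{prop:smoothing} applies.
\end{proof}

\subsection{A logarithmic twist}

Let $V=W=\R^m$, $m\geq 2$. For $\xi,\eta\neq0$ set
\[T(\xi,\eta)=|\xi||\eta|\sum_{i=1}^m\gamma\Big(\frac{\xi_i}{|\xi|},\frac{\eta_i}{|\eta|}\Big),\qquad \gamma(s,t)=st\log\Big(s^2+t^2+\frac1m\Big),\]
and let $T=0$ otherwise. The mixed derivatives of $T$ are unbounded as $m\to\infty$, but the pure ones are not.

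\begin{Lemma}\label{lem:log}
The function $h=6|\xi||\eta|-T$ is a regular element of $\mathcal H(W,V)$.
\end{Lemma}
\proof
Clearly $h(-\xi,-\eta)=h(\xi,\eta)$, and $h$ is symmetric in $\xi,\eta$. For unit vectors $\xi,\eta$ and $v\perp\xi$,
\[T_{\xi\xi}(v,v)=\sum_i\gamma_{ss}(\xi_i,\eta_i)v_i^2+|v|^2\sum_i(\gamma-s\gamma_s)(\xi_i,\eta_i).\]
With $r=s^2+t^2+\frac1m$ we compute
\[\gamma_{ss}=\frac{st}r\Big(6-\frac{4s^2}r\Big),\qquad \gamma-s\gamma_s=-\frac{2s^3t}r.\]
Thus $|\gamma_{ss}|\leq3$ and $|\gamma-s\gamma_s|\leq2|st|$. It follows that $|T_{\xi\xi}(v,v)|\leq5|v|^2$, and so $h_{\xi\xi}(v,v)\geq|v|^2$.
\endproof

\begin{proof}[Proof of Theorem \ref{mainthm:log}]
We take the domain given by Lemma \ref{lem:log} and Proposition \ref{prop:regular}. Suppose that $A_h$ contains a graph over a subspace $E$ of dimension $\alpha m>0$, and let $P$ be the orthogonal projection onto $E$. Let $b$ be a uniformly random vector of the standard basis, and let $\sigma$ be uniformly distributed in $\{\pm m^{-1/2}\}^m$. Both have covariance matrix $\frac1mI$. Therefore the sum $\mu$ of the laws of $(b,Pb)$ and $(\sigma,-P\sigma)$ is balanced, and $\mathbb E|Pb|^2=\mathbb E|P\sigma|^2=\alpha$.

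Since $\langle b,Pb\rangle\geq0$, we have $T(b,Pb)\geq0$, and so $h(b,Pb)\leq6|Pb|$.

Next assume $P\sigma\neq0$. Put $\omega=P\sigma/|P\sigma|$ and $y_i=\sqrt m\,|\omega_i|$, so that $\langle\sigma,\omega\rangle=|P\sigma|$ and $\sum y_i^2=m$. Using $\log(2+y^2)\leq\log2+y/\sqrt2$ for $y\geq0$, we get
\[T(\sigma,\omega)=-|P\sigma|\log m+\sum_i\sigma_i\omega_i\log(2+y_i^2)\leq-|P\sigma|\log m+2.\]
As $T$ is odd in $\eta$, this gives $h(\sigma,-P\sigma)\leq8|P\sigma|-|P\sigma|^2\log m$, which also holds when $P\sigma=0$. By Lemma \ref{lem:obstruction},
\[0\leq\phi_\mu(h)\leq14\sqrt\alpha-\alpha\log m,\]
that is, $\alpha\leq196/(\log m)^2$.
\end{proof}

\section{Domains without planes}\label{sec:ribbons}

In this section $2\leq k\leq l$ and $W=V\oplus U$. Over a unit vector $\eta$ we decompose
\[x=u+y_0\eta+y',\qquad u\in\eta^\perp\subset V,\quad y=(y_0,y')\in\R\oplus U.\]
The quadric $\{y=0\}$ contains the graph of every element of the space $\mathfrak s$ of skew endomorphisms of $V$. We will thicken a piece of this quadric very slightly, and then bend it. The twisting of the quadric keeps the boundary non-degenerate, even though the bending is much larger than the thickness.

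\subsection{The ribbon}

Fix a Euclidean structure on $\mathfrak s$. For $\xi,\eta\in V$ define $\xi\wedge\eta\in\mathfrak s$ by $\langle A,\xi\wedge\eta\rangle=\langle\xi,A\eta\rangle$. By a \emph{profile} we mean a norm $N(r,\sigma)$ on $\R\oplus\mathfrak s$ that is even in $r$, is smooth off the origin, and whose Hessian is degenerate only in the radial direction. Let $\mathcal B$ be the unit ball of the dual norm.

For unit $\eta$, the body $\{(r,A\eta):(r,A)\in\mathcal B\}\subset\R\oplus\eta^\perp$ has support function $(r,\xi)\mapsto N(r,\xi\wedge\eta)$. It is therefore smooth, positively curved, and symmetric in $r$. We write it as
\[\{(r,u):\ g(\eta,u)\leq1,\ |r|\leq w(\eta,u)\},\qquad g(\eta,u)=\max_{0\neq\xi\in\eta^\perp}\frac{\langle\xi,u\rangle}{N(0,\xi\wedge\eta)}.\]
The function $g$ is smooth for $u\neq0$. On $\{g<1\}$, the function $w$ is smooth and positive, with negative definite Hessian in $u$. The \emph{ribbon} is the compact set
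\[R=\{[\eta:u]:\ |\eta|=1,\ u\perp\eta,\ g(\eta,u)\leq1\},\]
and its \emph{edge} is the subset where $g=1$. The following is proved in Appendix \ref{app:generic}.

\begin{Lemma}\label{lem:generic}
There is a profile for which the edge contains no $2$-plane.
\end{Lemma}

We fix such a profile. The $2$-planes in $R$ form a compact set. Hence there is $r_0\in(0,1)$ such that each of them meets $\{g<r_0\}$. Fix also $r_0<r_1<r_2<1$.

\subsection{Thickening and bending}

Let $\xi'$ be the component of $\xi\in W$ in $V$. For $\epsilon>0$ define
\[h^\epsilon(\xi,\eta)=N(\epsilon|\xi||\eta|,\xi'\wedge\eta).\]
As $N$ is convex and $N_r>0$ for $r>0$, the chain rule shows that $h^\epsilon$ is regular. Let $\Omega_\epsilon$ be the interior of $A_{h^\epsilon}$. Comparing support functions, we see that the slice of $\overline\Omega_\epsilon$ over a unit vector $\eta$ is the union of the balls
\begin{equation}\label{eq:balls}
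|u-\bar u|^2+|y|^2\leq\epsilon^2w(\eta,\bar u)^2,\qquad g(\eta,\bar u)\leq1.
\end{equation}

\begin{Lemma}\label{lem:thickness}
For small $\epsilon$, over $\{g\leq r_2\}$ the domain $\Omega_\epsilon$ is given by $|y|<\epsilon w^\epsilon(\eta,u)$, where $w^\epsilon$ is smooth and $w^\epsilon\to w$ in $C^2$ as $\epsilon\to0$.
\end{Lemma}
\proof
By \eqref{eq:balls}, $(w^\epsilon)^2$ is the maximum over $\bar u$ of $w(\eta,\bar u)^2-\epsilon^{-2}|u-\bar u|^2$. A maximum point lies within $O(\epsilon)$ of $u$, so it is interior and solves $\bar u=u+\frac{\epsilon^2}2\nabla_u(w^2)(\eta,\bar u)$. By the implicit function theorem it is unique, and smooth in $(\epsilon,\eta,u)$ up to $\epsilon=0$. The maximum equals $w^2-\frac{\epsilon^2}4|\nabla_u(w^2)|^2$ evaluated at $(\eta,\bar u)$, and the claim follows.
\endproof

\begin{Lemma}\label{lem:not_quadratic}
Let $m=k+2$. On no great circle of the unit sphere of $V=\R^{k+1}$ does $f(\eta)=\sum_i\eta_i^{2m}$ agree with a quadratic form.
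\end{Lemma}
\proof
On a great circle, $\eta_i=\mathrm{Re}(c_ie^{\sqrt{-1}t})$. The Fourier coefficient of $f$ at frequency $2j$, $0\leq j\leq m$, is a positive multiple of $\sum_{c_i\neq0}|c_i|^{2m}(c_i/\bar c_i)^j$. For a quadratic form it would vanish at the $k+1$ consecutive values $j=2,\dots,m$. The numbers $c_i/\bar c_i$ take at most $k+1$ distinct values, each with positive total weight, so this contradicts the invertibility of the Vandermonde matrix.
\endproof

Choose a smooth function $\chi$ that equals $1$ on $[0,r_0]$ and vanishes on $[r_1,\infty)$, and set $b(\eta,u)=\chi(g(\eta,u))f(\eta)$. It is smooth, and even in $(\eta,u)$. Hence
\[[\eta:x]\mapsto[\eta:x+\delta\,b(\eta,u)\,\eta],\qquad|\eta|=1,\]
is a flow of diffeomorphisms of $\RP^n\setminus\Lambda$. Let $\Omega_{\epsilon,\delta}$ be the image of $\Omega_\epsilon$ at time $\delta$.

\subsection{The second fundamental form}

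We extend $y,b,w,w^\epsilon$ to positively $1$-homogeneous functions of $(\eta,x)$. Thus $y_0=\langle\eta,x\rangle/|\eta|$, while $y'$ is linear. All derivatives below are taken in the linear coordinates $(\eta,x)$, at a point with $|\eta|=1$, and in the affine chart tangent to the unit sphere at $\eta$.

A vector in this chart has the form $Y=(\theta,v+t)$, with $\theta,v\in\eta^\perp\subset V$ and $t\in\R\eta\oplus U$. Write $p=(\theta,v)$. Direct differentiation gives
\begin{equation}\label{eq:derivatives}
\begin{gathered}
dy_0(Y)=\langle\eta,t\rangle+\langle\theta,u\rangle,\qquad \Hess y_0(Y,Y)=2\langle\theta,v\rangle-y_0|\theta|^2,\\
du(Y)=v-y_0\theta-\langle\theta,u\rangle\eta.
\end{gathered}
\end{equation}
In particular, the vectors tangent to the quadric $\{y=0\}$ at $(\eta,u)$ are $Y^0(p)=(\theta,v-\langle\theta,u\rangle\eta)$. For $g(\eta,u)<1$, let $S(p)$ be the value on $Y^0(p)$ of the Hessian of $w$ at $(\eta,u)$.

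\begin{Lemma}\label{lem:pencil}
Let $\alpha\in\R$ and $\beta\geq0$, not both zero. Then the form $2\alpha\langle\theta,v\rangle-\beta S(p)$ has $k$ positive and $k$ negative eigenvalues.
\end{Lemma}
\proof
This is clear for $\beta=0$, so let $\beta>0$. On the subspace $\{\theta=0\}$ the form is positive definite, because $w$ is strongly concave in $u$.

Choose $A\in\mathfrak s$ with $A\eta=u$ and $(w(\eta,u),A)\in\mathcal B$. The vectors $(\theta,A\theta)$, $\theta\perp\eta$, are tangent to the quadric, and their coordinates $p$ fill a subspace complementary to $\{\theta=0\}$. On this subspace $\langle\theta,v\rangle=\langle\theta,A\theta\rangle=0$. Moreover, the definition of $w$ gives
\[w\big(\eta+\tau\theta,A(\eta+\tau\theta)\big)\geq w(\eta,u)\,|\eta+\tau\theta|,\]
with equality at $\tau=0$. Hence $S(p)\geq w(\eta,u)|\theta|^2$, and our form is negative definite on this subspace. Lemma \ref{lem:skew} concludes the proof.
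\endproof

\begin{Proposition}\label{prop:bending}
There is $\epsilon_0>0$ such that for $0<\epsilon\leq\epsilon_0$ and $0\leq\delta\leq\epsilon_0$, $\Omega_{\epsilon,\delta}$ is a standard domain of type $(k,l)$.
\end{Proposition}
\proof
It suffices to verify the type. Indeed, decreasing $\delta$ then joins $\Omega_{\epsilon,\delta}$ to $\Omega_\epsilon$, which is standard by Proposition \ref{prop:regular}. Over $\{g>r_1\}$ the two domains coincide, so we consider a boundary point with $g\leq r_1$. Near it the domain is $\{G<0\}$, where
\[G=|\tilde y|-\epsilon w^\epsilon,\qquad\tilde y=(y_0-\delta b,\ y').\]
At this point $y=O(\epsilon+\delta)$. Here and below, all estimates are uniform in the point, and $o(1)$ refers to $\epsilon,\delta\to0$.

\textit{Step 1.} Let $\nu=\tilde y/|\tilde y|$, with first coordinate $\nu_0$. For $Y\in\ker dG$, let $\zeta$ be the component of $d\tilde y(Y)$ orthogonal to $\nu$, so that $d\tilde y(Y)=\zeta+\epsilon\,dw^\epsilon(Y)\,\nu$. By \eqref{eq:derivatives}, $db(Y)$ and $dw^\epsilon(Y)$ depend only on $p$, and are $O(|p|)$. It follows that $p$ and $\zeta\in\nu^\perp$ are linear coordinates on $\ker dG$, where $\dim\nu^\perp=l-k$, and that
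\begin{equation}\label{eq:near_quadric}
Y=Y^0(p)+O\big(|\zeta|+(\epsilon+\delta)|p|\big).
\end{equation}

\textit{Step 2.} Since $|\tilde y|=\epsilon w^\epsilon$ at our point,
\begin{align*}
\Hess G(Y,Y)=\frac{|\zeta|^2}{\epsilon w^\epsilon}&+\nu_0\big(2\langle\theta,v\rangle-y_0|\theta|^2-\delta\Hess b(Y,Y)\big)\\&-\epsilon\Hess w^\epsilon(Y,Y).
\end{align*}
Put $a=|\nu_0|+\epsilon$. By \eqref{eq:near_quadric} and Lemma \ref{lem:thickness}, the right hand side is
\[\frac{|\zeta|^2}{\epsilon w^\epsilon}+2\nu_0\langle\theta,v\rangle-\epsilon S(p)+a\Big(o(1)|p|^2+O\big(|\zeta||p|+|\zeta|^2\big)\Big).\]

\textit{Step 3.} Substitute $\zeta=\sqrt{a\epsilon w^\epsilon}\,\zeta'$ and divide by $a$. With $\alpha=\nu_0/a$ and $\beta=\epsilon/a$, the form becomes
\[|\zeta'|^2+2\alpha\langle\theta,v\rangle-\beta S(p)+o(1)\big(|p|^2+|\zeta'|^2\big).\]
By Lemma \ref{lem:pencil}, the main term has $k$ negative and $k+(l-k)=l$ positive eigenvalues. Its parameters range over the compact set given by $g(\eta,u)\leq r_1$, $|\alpha|+\beta=1$, $\beta\geq0$, so these eigenvalues are bounded away from zero. The error term therefore does not affect the signature when $\epsilon$ and $\delta$ are small.
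\endproof

\begin{proof}[Proof of Theorem \ref{mainthm:no_plane}]
By Proposition \ref{prop:bending}, it suffices to show that $\overline\Omega_{\delta^2,\delta}$ contains no $2$-plane when $\delta$ is small. Suppose otherwise. Then along a sequence $\delta_j\to0$ this set contains the graph of a linear map $L_j:E_j\to W$ with $\dim E_j=3$. The maps $L_j$ are uniformly bounded by \eqref{eq:balls}. Passing to a subsequence, the graphs converge to the graph of a map $L:E\to W$, which lies in the ribbon $R$.

For a unit vector $\eta\in E_j$, let $u_j(\eta)$ be the $u$-coordinate of $L_j\eta$. By \eqref{eq:balls},
\[\delta_j^{-1}\langle\eta,L_j\eta\rangle=b(\eta,u_j(\eta))+O(\delta_j).\]
Thus on the unit sphere of $E$, the function $b(\eta,L\eta)$ is a uniform limit of quadratic forms, and so is itself a quadratic form. By the choice of $r_0$, it coincides with $f$ on a non-empty open subset of this sphere. By analyticity, $f$ is a quadratic form on the whole unit sphere of $E$, contradicting Lemma \ref{lem:not_quadratic}.
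\end{proof}

\appendix

\section{Generic profiles}\label{app:generic}

\begin{proof}[Proof of Lemma \ref{lem:generic}]
Let $\mathcal M$ be the manifold of pairs $(\iota,L)$, where $\iota:\R^3\to V$ is a linear isometric embedding and $L:\R^3\to V$ is linear. Set $m=\dim\mathcal M+1$. Let $\mathcal P$ be a small open ball around $0$ in the space of even polynomials on $\mathfrak s$ of degree at most $2m-2$. For $P\in\mathcal P$,
\[N^P(r,\sigma)=|(r,\sigma)|\Big(1+P\Big(\frac{\sigma}{|(r,\sigma)|}\Big)\Big)\]
is a profile. Denote the corresponding function $g$ by $g^P$.

For $u\neq0$, the maximum defining $g^P(\eta,u)$ is attained at a unique unit vector $\xi$, which depends smoothly on $(P,\eta,u)$. Put $\sigma=\xi\wedge\eta/|\xi\wedge\eta|$. Since $\xi$ is a critical point, the derivative of $g^P(\eta,u)$ in a direction $\dot P$ is
\begin{equation}\label{eq:envelope}
-g^P(\eta,u)\frac{\dot P(\sigma)}{1+P(\sigma)}.
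\end{equation}

Fix unit vectors $v_1,\dots,v_{2m}\in\R^3$, any three of which are linearly independent. For $(P,\iota,L)\in\mathcal P\times\mathcal M$ put $\eta_j=\iota v_j$, and let $u_j$ be the component of $Lv_j$ orthogonal to $\eta_j$. When $u_j\neq0$, let $\sigma_j$ be the element attached above to $(P,\eta_j,u_j)$. For a set $I\subset\{1,\dots,2m\}$ of size $m$, let $\mathcal U_I\subset\mathcal P\times\mathcal M$ be the open set on which the $\sigma_j$, $j\in I$, are defined and pairwise distinct up to sign. Define
\[F_I:\mathcal U_I\to\R^m,\qquad F_I=\big(g^P(\eta_j,u_j)\big)_{j\in I}.\]
For $j\in I$, the polynomial $\prod_{i\in I\setminus\{j\}}(1-\langle\sigma,\sigma_i\rangle^2)$ is non-zero at $\sigma_j$ and vanishes at the other $\sigma_i$, $i\in I$. By \eqref{eq:envelope}, $F_I$ is a submersion. Hence $F_I^{-1}(1,\dots,1)$ is a manifold of dimension $\dim\mathcal P-1$, and its projection to $\mathcal P$ has measure zero. Choose $P$ outside all these projections.

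Suppose that the edge for $N^P$ contains a $2$-plane. Write it as $\{[\iota v:Lv]\}$ with $(\iota,L)\in\mathcal M$. Then $g^P(\eta_j,u_j)=1$ for all $j$. Up to sign, $\sigma_j$ determines a two-dimensional subspace of $V$ containing $\eta_j$, and no such subspace contains three of the $\eta_j$. Thus at least $m$ of the $\sigma_j$ are pairwise distinct up to sign. This means that $(P,\iota,L)\in F_I^{-1}(1,\dots,1)$ for some $I$, contrary to the choice of $P$.
\end{proof}

\end{document}
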